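# The Antal–Pisztora theorem for all finitely presented groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, on every Cayley graph of a finitely presented group and at every parameter above the uniqueness threshold $p_u$, the chemical distance in Bernoulli percolation is at most a constant times the graph distance, up to an exponentially unlikely event. For amenable groups this covers the whole supercritical phase. We deduce local uniqueness with an exponential error bound, exponential cluster repulsion, and analyticity of the percolation probability. Finite presentation cannot be dropped: we construct an amenable Cayley graph on which the chemical distance between two neighbours has an arbitrarily heavy tail at every parameter in $(p_c,1)$. These results answer two questions of Gorski and Procaccia and disprove a conjecture of Timár.

## 1. Introduction

Let $G=(V,E)$ be an infinite, connected, locally finite, transitive graph with a fixed vertex $o$. Write $\mathbb P_q$ for Bernoulli bond percolation with parameter $q$, $\mathcal K_v$ for the cluster of $v$, and $\theta(q)=\mathbb P_q(|\mathcal K_o|=\infty)$. Let $p_c\le p_u$ be the thresholds for existence and uniqueness of an infinite cluster. They coincide if $G$ is amenable. The *chemical distance* $d_\omega(x,y)$ is the length of a shortest open path from $x$ to $y$.

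### Previous results

Antal and Pisztora [AP] proved that on Euclidean lattices, for every $q>p_c$, the chemical distance between connected points is at most linear in their distance, outside an exponentially unlikely event. Gorski and Procaccia [GP] extended this to transitive graphs of polynomial growth, using the local uniqueness theorem of [CMT]. They also proved it for all finitely presented groups when $q$ is close to $1$. In a different regime, lying below $p_u$, Hutchcroft [H1] compared the two distances under the $L^2$ boundedness condition.

Gorski and Procaccia asked whether their result for finitely presented groups can be pushed down to $p_u$ beyond polynomial growth. They also asked whether it fails on some transitive graph with $p_u<1$. Earlier, Timár [T1, Question 2.7] conjectured that in supercritical percolation on any transitive graph, two neighbours conditioned to be connected have finite expected chemical distance.

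Supercritical sharpness is now known on all transitive graphs [DERST], as is anchored isoperimetry [DLRSV]. These results do not control how quickly two large clusters meet, as Theorem 4 below shows.

### New results

Call $G$ *admissible* if it is unimodular and there is an integer $\Delta\ge1$ such that every cycle is a mod 2 sum of cycles of length at most $\Delta$. Every Cayley graph of an infinite finitely presented group is admissible.

**Theorem 1.** *Let $G$ be admissible and $p_u<q_0<1$. There is $K<\infty$ such that for all $q\in[q_0,1]$, all $x,y\in V$ and all $t\ge \operatorname{dist}(x,y)$,*
$$\mathbb P_q\big(Kt<d_\omega(x,y)<\infty\big)\le e^{-t}.$$

For example, this holds for all $q>p_c$ on polycyclic groups and solvable Baumslag–Solitar groups, and for all $q>p_u$ on hyperbolic groups and on $\mathrm{SL}_3(\mathbb Z)$.

**Theorem 2.** *Let $G$ be admissible and $p_u<q_0<1$. There are $\delta,c,C>0$ such that (a) and (b) hold for all $q\in[q_0,1]$ and all integers $r,m\ge1$.*

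*(a) With probability at least $1-Ce^{-cr}$, exactly one cluster of the configuration restricted to the ball $B_r(o)$ meets both $B_{\delta r}(o)$ and the sphere of radius $r$.*

*(b) The probability that $\mathcal K_o$ is finite, but no set of at most $m$ closed edges separates $o$ from infinity, is at most $Ce^{-cm}$.*

*(c) The functions $\theta(q)$ and $\mathbb P_q(x\leftrightarrow y)$ are analytic on $(p_u,1)$.*

**Corollary 3.** *On every admissible graph, $\theta$ is analytic on $(p_c,1)$. Moreover, for every $q>p_c$, the probability that $\mathcal K_o$ is finite and at least $m$ edges join it to infinite clusters decays exponentially in $m$.*

*Proof.* For amenable $G$ use Theorem 2. A closed set separating $o$ from infinity contains every edge between $\mathcal K_o$ and an infinite cluster. For nonamenable $G$, Hermon and Hutchcroft [HH] proved that $\theta$ is analytic on $(p_c,1)$ and that $\mathbb P_q(m\le|\mathcal K_o|<\infty)$ decays exponentially for $q>p_c$. ∎

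Among amenable graphs, analyticity was known for Euclidean lattices, for finitely presented groups near $q=1$ [GeP], and for polynomial growth [MP]. The second assertion is Pete's cluster repulsion conjecture, restricted to admissible graphs. Among amenable graphs it was known for Euclidean lattices [Pe] and polynomial growth [MP]. See [DLRSV, §2] for its status in general.

**Theorem 4.** *Let $f:\mathbb N\to(0,1]$ tend to $0$. There is an amenable Cayley graph with $p_u=p_c<1$, and an edge $xy$, such that for every $q\in(p_c,1)$,*
$$\mathbb P_q\big(r<d_\omega(x,y)<\infty\big)\ge f(r)\quad\text{for infinitely many }r.$$

Taking $f(r)=(r+1)^{-1/2}$ disproves Timár's conjecture.

### Method

The proofs in [AP, GP] renormalise, which requires local uniqueness in a ball to fail with a probability that beats the entropy of choosing balls. Under exponential growth this is not available near $p_u$. We replace balls by small random sets.

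Section 4 shows that a connection between large clusters is usually certified by a short path. Section 5 shows that a disconnection is certified by a small closed cut, except on an event rare enough to beat the volume growth. Both rest on Lemma 3.1, a local version of the "many touches" estimate of [DERST], whose midpoint idea we use. A classical argument from query complexity then gives a test for local uniqueness that reads few edges (Section 6). Finally, a tree expansion in the spirit of [AN] shows that failures form small clusters (Section 7). Unimodularity is used only once, in Section 6.

## 2. Preliminaries

In Sections 2–8, $G$ is admissible of degree $d$, and $p_u<q_0<1$, $q\in[q_0,1]$. Constants may depend on $G$ and $q_0$, but never on $q$. Put
$$\lambda=\tfrac14(q_0-p_u),\qquad p_-=p_u+\lambda,\quad p=p_u+2\lambda,\quad p_+=p_u+3\lambda .$$
Give the edges independent uniform labels in $[0,1]$. An edge is *$a$-open* if its label is at most $a$, and $\omega_a$ is the set of such edges.

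We use the Harris inequality and the following standard facts (see [LP]).

- The infinite cluster is unique at every parameter above $p_u$.
- Since $p_u<1$, the graph has one end.
- Every vertex lies on a bi-infinite geodesic.
- On any transitive graph, the edge boundary of a finite set $W$ satisfies
$$|\partial W|\ge |W|/(2r)\quad\text{whenever }|B_r|\ge2|W|. \tag{2.1}$$

Write $A^r$ for the set of vertices within distance $r$ of $A$. A set is *$\Delta$-connected* if it is connected when jumps of length at most $\Delta$ are allowed. For finite $A$ let
$$\Phi(A)=\min\{|\partial W|:A\subset W,\ W\text{ finite}\}.$$
For disjoint sets $T,S$, let $\tau(T,S)$ be the number of edges between them. We call these edges *touches*. The graph $G-S$ is obtained by deleting the vertices of $S$.

### Geometry

Part (a) below is from [BB, T2], and part (b) is from [GP].

**Lemma 2.1.**

*(a) If $W$ and $V\setminus W$ are connected, then the set of vertices of $W$ with a neighbour outside $W$ is $\Delta$-connected.*

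*(b) Let $F\subset V$. If $u,u'$ are joined by a path in $F^\Delta$ and by a path in $V\setminus F$, then they are joined by a path in $F^\Delta\setminus F$.*

*(c) There is $C_0\ge1$ such that every finite connected $A$ satisfies $\operatorname{diam}A\le2\Delta\Phi(A)$ and $|A|\le C_0\Phi(A)^2$.*

*Proof.* (a) Suppose the set splits into two nonempty parts at distance greater than $\Delta$, and split $\partial W=\Pi_1\sqcup\Pi_2$ accordingly. Some cycle uses exactly one edge of each $\Pi_i$. Hence some cycle of length at most $\Delta$ uses an odd number of edges of $\Pi_1$. It uses an even number of edges of $\partial W$, so it also meets $\Pi_2$. This is a contradiction.

(b) Assume $u\ne u'$, and call the two paths $\beta$ and $\gamma$ respectively. Write $\beta+\gamma$ as a mod 2 sum of short cycles, and add to $\beta$ those that meet $F$. The resulting edge set lies in $F^\Delta$. It also equals $\gamma$ plus the other cycles, so it avoids $F$. Its vertices of odd degree are $u$ and $u'$, so it contains the required path.

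(c) Take $W$ attaining $\Phi(A)$. Pass to its component containing $A$, and add the finite components of the complement. Now $W$ and $V\setminus W$ are connected. By (a), the inner boundary $\Sigma$ of $W$ has diameter at most $\Delta\Phi(A)$. A bi-infinite geodesic through a vertex of $W$ meets $\Sigma$ on both sides of it, so that vertex is within $\frac12\operatorname{diam}\Sigma$ of $\Sigma$. This gives the first bound.

Applied to balls, the first bound gives $|\partial B_j|\ge j/\Delta$, so $|B_r|\ge cr^2$. The second bound now follows from (2.1). ∎

**Cores.** Fix a configuration and $\ell\ge1$. A vertex $u$ is *$\ell$-large* if $\mathcal K_u$ is infinite or $\Phi(\mathcal K_u)\ge\ell$. In that case its *core* $Q_u(\ell)$ is the smallest chemical ball about $u$ with $\Phi\ge\ell$. Otherwise put $Q_u(\ell)=\mathcal K_u$. By Lemma 2.1(c), applied to the preceding chemical ball when $u$ is large,
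$$|Q_u(\ell)|\le C_1\ell^2,\qquad Q_u(\ell)\subset B_{3\Delta\ell}(u), \tag{2.2}$$
where $C_1=(d+1)C_0$. The core, and whether $u$ is large, are determined by the edges having an endpoint in the core.

**Cavities.** Let $S$ be finite and connected, and let $r\ge1$. A *cavity* is a component $O$ of $\{v:\operatorname{dist}(v,S)\ge r\}$. Its *shell* $\Sigma(O)$ consists of its vertices at distance exactly $r$ from $S$. These are exactly its vertices with a neighbour outside $O$.

The complement of a cavity is connected, so shells are $\Delta$-connected. Exactly one cavity is infinite, and its complement is finite. Thus
$$\Phi(O)\le d|\Sigma(O)|\ \text{ if $O$ is finite},\qquad \Phi(S)\le d|\Sigma(O)|\ \text{ if $O$ is infinite}. \tag{2.3}$$

### Two facts about touches

An *exploration* of $\omega_b$ starts from a fixed finite vertex set. Using only earlier answers, it repeatedly picks an unqueried edge leaving the current set and asks whether it is $b$-open. If so, it adds the other endpoint. The following sprinkling bound is of the type used in [H2, DERST].

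**Lemma 2.2.** *Let $a\le b-\lambda$, and let $T\subset V$ be a function of $\omega_a$. The probability that, at some time in an exploration of $\omega_b$, the current set is disjoint from $T$ and at least $k$ edges leading into $T$ have been queried is at most $e^{-\lambda k}$.*

*Proof.* Given $\omega_a$ and the earlier answers, each queried edge is $b$-closed with probability at most $(1-b)/(1-a)\le e^{-\lambda}$. The first $\lceil k\rceil$ queried edges leading into $T$ must all be closed. ∎

**Lemma 2.3.** *Let $S$ be finite and $N\subset S^r\setminus S$. Open the edges of $G-S$ independently, each with probability at least $\eta$. Let $T$ be the set of vertices joined to $N$ by open paths of length less than $r$. With probability at least $1/2$,*
$$\tau(T,S)\ge\big\lfloor\eta^r|N|/|B_{2r}|\big\rfloor.$$

*Proof.* Choose at least $|N|/|B_{2r}|$ points of $N$ at mutual distances greater than $2r$. From each, take a shortest path to $S$ without its last step. These paths are disjoint, each ends next to $S$, and each is open with probability at least $\eta^r$. A binomial variable is at least the integer part of its mean with probability at least $1/2$. ∎

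## 3. Creeping along a shell

The next lemma says that a cluster can be made to follow a shell and collect touches, at an arbitrarily small cost per touch.

**Lemma 3.1.** *For $a\in(p_u,1)$ and $\varepsilon>0$ there are integers $r,L\ge1$ and $c>0$ with the following property. Let $S$ be finite and connected with $|S|\ge L$. Let $\Sigma$ be a nonempty set of vertices at distance exactly $r$ from $S$, and let $Y\subset\Sigma$ meet every $\Delta$-component of $\Sigma$. Put $t=|\Sigma|/L$. With probability at least $ce^{-\varepsilon t}$, the set of vertices joined to $Y$ by $a$-open paths in $\Sigma^L\setminus S$ has at least $t$ touches with $S$.*

*Proof.* Work in $\omega_a$ and write $\theta=\theta(a)$. Choose an integer $M\ge1$ with $(a\theta/2)^{8/(M\theta)}\ge e^{-\varepsilon}$, and put $\delta=\frac\theta4(1-a)^M$.

*Step 1: a local estimate.* We have $\mathbb P(A\not\leftrightarrow\infty)\to0$ uniformly as $|A|\to\infty$. Indeed, a sufficiently large $A$ contains $k$ points at mutual distances greater than $2j$. The events that their clusters have at least $j$ vertices are independent, so
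$$\mathbb P(A\not\leftrightarrow\infty)\le(1-\theta)^k+k\,\mathbb P(j\le|\mathcal K_o|<\infty).$$

Choose $m$ so that $\mathbb P(m\le|\mathcal K_o|<\infty)\le\delta/3$, and $\mathbb P(A\not\leftrightarrow\infty)\le\delta/3$ whenever $|A|\ge m$. By uniqueness of the infinite cluster, there is $R_0\ge m$ such that each of the finitely many sets $A\subset B_{2m+2\Delta}(v)$ with $|A|\ge m$ satisfies
$$\mathbb P\big(|\mathcal K_v|\ge m,\ v\not\leftrightarrow A\text{ in }B_{R_0}(v)\big)\le\delta. \tag{3.1}$$
Set $r=m+\Delta$ and take $L\ge\max(R_0+\Delta,\ 8|B_{R_0}|/\theta)$.

Let $v\in\Sigma^\Delta$, so that $m\le\operatorname{dist}(v,S)\le m+2\Delta$. Let $T_v$ be the cluster of $v$ in $B_{R_0}(v)\setminus S$. Then $\mathbb P(|T_v|\ge m)\ge\theta$.

Suppose that $|T_v|\ge m$ and $\tau(T_v,S)<M$. Given the edges of $G-S$, all these touches are closed with probability at least $(1-a)^M$. In that case the event in (3.1) occurs for $A=S\cap B_{2m+2\Delta}(v)$, a set with at least $m$ vertices. By the choice of $\delta$,
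$$\mathbb P\big(\tau(T_v,S)\ge M\big)\ge3\theta/4. \tag{3.2}$$

*Step 2: adding sources.* For a deterministic $X\subset\Sigma^\Delta$, let $H(X)$ be the set of vertices joined to $X$ by open paths in $\Sigma^L\setminus S$. Put $g(X)=\mathbb E\,\tau(H(X),S)$. Suppose that $Y\subset X$ and $g(X)<2t$.

Then some $v\in\Sigma$ has $\mathbb P(v\in H(X))\le\theta/2$. Otherwise, by (3.2), for each $v\in\Sigma$ the set $T_v$ would lie in $H(X)$ and have a touch with probability at least $\theta/4$. A given touch belongs to at most $|B_{R_0}|$ of the sets $T_v$. So we would have $g(X)\ge\theta|\Sigma|/(4|B_{R_0}|)\ge2t$.

Follow a path in $\Sigma^\Delta$ from $Y$ to such a vertex, and let $v$ be its first vertex with $\mathbb P(v\in H(X))\le\theta/2$. Applying Harris' inequality to the preceding vertex and edge gives
$$a\theta/2\le\mathbb P(v\in H(X))\le\theta/2. \tag{3.3}$$
With probability at least $\theta/4$ we have $v\notin H(X)$ and $\tau(T_v,S)\ge M$. On this event $T_v$ is disjoint from $H(X)$. Hence $g(X\cup\{v\})\ge g(X)+M\theta/4$.

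*Step 3: conclusion.* Starting from $Y$ and adding at most $8t/(M\theta)+1$ vertices in this way, we reach a deterministic $X$ with $g(X)\ge2t$. Since always $\tau(H(X),S)\le dL|B_L|t$, the increasing event $\{\tau(H(X),S)\ge t\}$ has probability at least $1/(dL|B_L|)$.

If the increasing events in (3.3) occur for all the added vertices, then $H(X)=H(Y)$. By Harris' inequality,
$$\mathbb P\big(\tau(H(Y),S)\ge t\big)\ge\frac{(a\theta/2)^{8t/(M\theta)+1}}{dL|B_L|}\ge ce^{-\varepsilon t}.\qquad∎$$

**Corollary 3.2.** *Let $a\in\{p_-,p\}$ and $b\ge a+\lambda$, and take $r,L$ from Lemma 3.1 with $\varepsilon=\lambda/2$. Fix $\Lambda\subset V$, a finite connected $A\subset\Lambda$, a finite $Y\subset\Lambda$, and $m\ge1$. Let $S$ be the set of vertices joined to $A$ by $b$-open paths in $\Lambda$.*

*Consider the event that $L\le|S|<\infty$ and some $\Sigma$, with $|\Sigma|=m$ and $\Sigma^L\subset\Lambda$, satisfies the hypotheses of Lemma 3.1 for $S$ and $Y$. This event has probability at most $Ce^{-cm}$.*

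*Proof.* Let $T$ be the set of vertices joined to $Y$ by $a$-open paths in $\Lambda$. On the event, $T$ is disjoint from $S$. Given $S$, the labels of $G-S$ are independent and uniform. So on the event, $\tau(T,S)\ge m/L$ with conditional probability at least $ce^{-\lambda m/(2L)}$.

Exploring $S$ queries all these touches. By Lemma 2.2, the joint probability is at most $e^{-\lambda m/L}$. Dividing gives the result. ∎

The next estimate is a special case of [DERST, Theorem 2]. Here it has a short proof.

**Corollary 3.3.** *For finite connected $A$, we have $\mathbb P_p(A\not\leftrightarrow\infty)\le Ce^{-c\Phi(A)}$.*

*Proof.* Use Corollary 3.2 with $a=p_-$, $b=p$ and $\Lambda=V$. We may assume $|A|\ge L$. Fix a bi-infinite geodesic $(v_i)$ with $v_0\in A$.

If $S$ is finite, the shell of its infinite cavity has some size $m\ge\Phi(A)/d$. It is $\Delta$-connected and meets the geodesic on both sides of $v_0$. So it contains some $v_i$ with $1\le i\le\Delta m$. Take $Y=\{v_i\}$ and sum over $i$ and $m$. ∎

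## 4. Short paths

**Lemma 4.1.** *For every $\varepsilon>0$ there is an integer $C_\varepsilon$ such that the following holds for all large integers $t$, with $\ell=C_\varepsilon t$. Let $S,A$ be disjoint finite connected sets with $\Phi(S),\Phi(A)\ge\ell$ and $\operatorname{dist}(S,A)\le3\sqrt t$. With probability at least $e^{-2\varepsilon t}$, the set of vertices joined to $A$ by $p_-$-open paths in $G-S$ of length at most $\ell$ has at least $t$ touches with $S$.*

*Proof.* Take $r,L$ from Lemma 3.1 for $(p_-,\varepsilon)$. We choose $C_\varepsilon$ large in terms of these. Let $\Sigma_A$ be the union of the shells of the cavities of $S$ that meet $A$.

Suppose first that $|\Sigma_A|\ge Lt$. We choose $\Sigma\subset\Sigma_A$ of size $Lt$, and $Y$, as follows.

- If $A$ is not contained in a cavity, it meets the shell of every cavity that it meets. Build $\Sigma$ one vertex at a time, each in $A$ or within $\Delta$ of an earlier one. Put $Y=\Sigma\cap A$.
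- If $A$ is contained in a cavity, follow a shortest path from $A$ towards $S$ until it reaches the shell, at $y$ say. Put $Y=\{y\}$ and take a $\Delta$-connected $\Sigma\ni y$. Require also that this path be open.

By Lemma 3.1 and Harris' inequality, we obtain $t$ touches with probability at least $cp_-^{3\sqrt t}e^{-\varepsilon t}\ge e^{-2\varepsilon t}$. The paths used have length at most $3\sqrt t+L|B_L|t\le\ell$.

Suppose now that $|\Sigma_A|<Lt$. If $C_\varepsilon>dL$, then (2.3) shows that all cavities meeting $A$ are finite. Their union with $A$ is a finite set with at most $d(|\Sigma_A|+|A\cap S^r|)$ boundary edges. Hence $|A\cap S^r|\ge(C_\varepsilon/d-L)t$. For $C_\varepsilon$ large, Lemma 2.3 gives $t$ touches with probability at least $1/2$. ∎

For $\ell=C_\varepsilon t$ and an integer $1\le\rho\le\sqrt t$, define the following event.

> $\mathcal G_v(\varepsilon,t,\rho)$: whenever $u,u'\in B_{\rho+1}(v)$ are $\ell$-large in $\omega_q$, their $\omega_q$-cores $Q_u(\ell)$ and $Q_{u'}(\ell)$ are joined by a $p$-open path in $B_{5\Delta\ell}(v)$ of length at most $e^{4\varepsilon t}$.

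For large $t$, this event depends only on edges in $B_{5\Delta\ell}(v)$, by (2.2).

**Proposition 4.2.** *There is $c_*>0$, independent of $\varepsilon$, such that for every $\varepsilon\in(0,\lambda/8)$, all sufficiently large $t$ (depending on $\varepsilon$), and all $1\le\rho\le\sqrt t$,*
$$\mathbb P\big(\mathcal G_v(\varepsilon,t,\rho)^c\big)\le e^{-c_*t}+\mathbb P_p\big(B_\rho(v)\not\leftrightarrow\infty\big).$$

*Proof.* Put $\Lambda=B_{5\Delta\ell}(v)$. Fix $x\in B_\rho(v)$ and $u\in B_{\rho+1}(v)$. Let $S_j$ be the chemical ball of radius $j$ about $x$ in $\omega_p$ restricted to $\Lambda$. For a set $A$, let
$$\mathcal E_j(A)=\{x\text{ is $\ell$-large in }\omega_p,\ S_j\cap A=\varnothing\}.$$
For $j\ge C_1\ell^2$, the vertex $x$ is $\ell$-large if and only if $\Phi(S_j)\ge\ell$, by (2.2).

*Step 1: a deterministic target.* Let $A$ be a possible value of the core of $u$ when $u$ is large. Thus $A$ is connected, $\Phi(A)\ge\ell$, $A^\ell\subset\Lambda$ and $\operatorname{dist}(x,A)\le3\sqrt t$. Put $\alpha_j=\mathbb P(\mathcal E_j(A))$. Let $T$ be the set of vertices joined to $A$ by $p_-$-open paths of length at most $\ell$.

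Let $j\ge C_1\ell^2$. Given $S_j$, the labels of $G-S_j$ are independent and uniform. So on $\mathcal E_j(A)$, Lemma 4.1 gives $\tau(T\setminus S_j,S_j)\ge t$ with conditional probability at least $e^{-2\varepsilon t}$.

If $\mathcal E_{j+\ell+1}(A)$ also occurs, then $T\cap S_{j+1}=\varnothing$, and the breadth-first exploration of $S_{j+1}$ queries all these touches. By Lemma 2.2,
$$e^{-2\varepsilon t}\alpha_j\le(\alpha_j-\alpha_{j+\ell+1})+e^{-\lambda t}.$$
As long as $\alpha_j\ge e^{-\lambda t/2}$, this implies $\alpha_{j+\ell+1}\le(1-\frac12e^{-2\varepsilon t})\alpha_j$. Iterating at most $\lceil\lambda te^{2\varepsilon t}\rceil$ times gives, for large $t$,
$$\alpha_{h+1}\le e^{-\lambda t/2},\qquad\text{where }h=\lceil e^{3\varepsilon t}\rceil. \tag{4.1}$$

*Step 2: many touches.* If $x\notin A$, let $T_A$ be the chemical ball of radius $h$ about $x$ in $\omega_p$ restricted to $\Lambda\setminus A$. The event $\mathcal E_{h+1}(A)$ occurs exactly when $\Phi(T_A)\ge\ell$ and all touches between $T_A$ and $A$ are $p$-closed. In that case $T_A=S_h$.

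Define $k$ by $(1-p)^{-2k}=e^{\lambda t/4}$. Then (4.1) gives
$$\mathbb P\big(\Phi(T_A)\ge\ell,\ \tau(T_A,A)\le2k\big)\le e^{-\lambda t/4}. \tag{4.2}$$

*Step 3: the random target.* Find $Q=Q_u(\ell)$ by breadth-first exploration of $\omega_q$. This queries only edges with an endpoint in $Q$. Suppose that $u$ is large and $\mathcal E_{h+1}(Q)$ occurs. Then $x\notin Q$, and one of three things happens.

- We have $\Phi(T_Q)\ge\ell$ and $\tau(T_Q,Q)\le2k$. Since $T_A$ is independent of $\{Q=A\}$, this has probability at most $e^{-\lambda t/4}$ by (4.2).
- More than $k$ touches between $T_Q$ and $Q$ were not queried, and all are $p$-closed. Conditioning on the exploration and on the labels of $G-Q$ bounds the probability by $(1-p)^k$.
- More than $k$ touches were queried. They lead into $S_h$, which is a function of $\omega_p$ and is disjoint from $Q$. Lemma 2.2 bounds the probability by $e^{-\lambda k}$.

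The total is at most $3e^{-2c_*t}$, with $c_*$ depending only on $p$ and $\lambda$. There are $e^{O(\sqrt t)}$ pairs $(x,u)$. So, outside an event of probability $e^{-c_*t}$, every $x\in B_\rho(v)$ in the infinite $p$-cluster is joined to the core of every large $u$ by a $p$-open path in $\Lambda$ of length at most $h+1$. Since $2h+2\le e^{4\varepsilon t}$, the proposition follows. ∎

## 5. Small closed cuts

**Proposition 5.1.** *Let $n$ be large and $R=n^3$. With probability at least $1-e^{-cR^2}$, the following holds for every $u\in B_n(v)$. Let $S$ be the cluster of $u$ in $\omega_q$ restricted to $B_R(v)$. For every $Q\subset B_n(v)\setminus S$ with $|Q|\le R^2$, some set of at most $R^6$ $p$-closed edges of $B_n(v)$ meets every path in $B_n(v)$ from $S$ to $Q$.*

*Proof.* Write $B_n=B_n(v)$ and $B_R=B_R(v)$. Since $|B_n|\le e^{Cn}$, it suffices to treat a fixed $u$. If $|S|\le R^2$, take the edges of $B_n$ leaving $S$. So we work on the event $|S|>R^2$.

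Take $r,L$ from Corollary 3.2 with $a=p$ and $b=q$. Call a cavity of $S$ *wide* if its shell has at least $n^2$ vertices, and *narrow* otherwise. By (2.3) and Lemma 2.1(c), every narrow cavity is finite and has at most $C_0d^2n^4$ vertices.

Let $\Sigma^*$ be the set of vertices of $B_n$ lying in shells of wide cavities. For $y\in B_n$, let $T_y$ be its cluster in $\omega_p$ restricted to $B_n$.

*Claim 1. Outside an event of probability $e^{-cR^2}$, we have $|\Sigma^*|<R^2$.*

For each point of $\Sigma^*$, choose a $\Delta$-connected subset of its shell that contains it and has $n^2$ vertices. Let $\Sigma$ be the union of these subsets, and put $m=|\Sigma|\ge|\Sigma^*|$. Then $\Sigma^L\subset B_R$.

Every $\Delta$-component of $\Sigma$ meets $B_n$ and has at least $n^2$ vertices. So we can take $Y\subset B_n$ with $|Y|\le m/n^2$ in Corollary 3.2. There are at most $e^{Cm/n}$ such sets $Y$. Summing $Ce^{Cm/n-cm}$ over $m\ge R^2$ proves the claim.

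*Claim 2. Outside an event of probability $e^{-cR^2}$, every $y\in B_n\setminus S$ has $|T_y\cap S^r|<R^2$.*

Fix $y$. Condition on $S$ and on the restriction of $\omega_p$ to $G-S$, and suppose that $y$ violates the claim. The edges of $G-S$ are now $p_+$-open independently, each with probability at least $\lambda$. By Lemma 2.3, with conditional probability at least $1/2$, the $p_+$-cluster of $y$ in $B_R$ has at least $cR^2$ touches with $S$. This cluster is disjoint from $S$. Lemma 2.2, with $a=p_+$ and $b=q$, and a union bound over $y$ prove the claim.

*Construction of the cut.* Assume both conclusions. Let $T$ be the union of the clusters $T_y$ that meet $Q$ or a wide cavity. It contains $Q$ and is disjoint from $S$. The set $\Pi$ of edges of $B_n$ leaving $T$ is $p$-closed and separates $Q$ from $S$ in $B_n$. It remains to bound its size.

Let $yz\in\Pi$ with $y\in T$. Then $z$ lies in no wide cavity. If $T_y$ meets a wide cavity, then the connected set $T_y\cup\{z\}$ leaves that cavity, so $T_y$ meets $\Sigma^*$. Thus $T_y$ is one of the at most $2R^2$ clusters meeting $Q\cup\Sigma^*$.

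Moreover, either $y\in S^r$, or $y$ and $z$ lie in the same cavity, which must be narrow. Each of our clusters has fewer than $R^2$ vertices in $S^r$. It also meets at most $R^2$ cavities, since it either lies in one cavity or meets the shell of each cavity that it meets. Therefore
$$|\Pi|\le d\cdot2R^2\cdot R^2(1+C_0d^2n^4)\le R^6.\qquad∎$$

## 6. Testing local uniqueness with few queries

Given $\rho,\ell,R$, call a vertex $v$ *good* if, in $\omega_q$,

1. $B_\rho(v)$ contains an $\ell$-large vertex, and
2. all $\ell$-large vertices of $B_{\rho+1}(v)$ are connected to each other within $B_R(v)$.

Otherwise call it *bad*. We shall have $R\ge\rho+2+3\Delta\ell$, so this depends only on the edges in $B_R(v)$.

The *state* of an edge records whether it is $p$-open and whether it is $q$-open. A *pattern* is an event prescribing the states of finitely many edges. Its *support* is the set of endpoints of these edges.

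**Proposition 6.1.** *For every $\delta>0$ there are $\rho,\ell,R$ as above, and numbers $0\le s\le R$, $M\ge1$ and $\alpha,\gamma\ge0$, with the following property. For each $q\in[q_0,1]$ there are events $\mathcal S_v,\mathcal R_v$ and weights $w(v,z)\ge0$ such that:*

*(i) If $v$ is bad, then $\mathcal S_v$ or $\mathcal R_v$ occurs. The event $\mathcal R_v$ depends only on edges in $B_R(v)$, and $\mathbb P(\mathcal R_v)\le\gamma$.*

*(ii) $\mathcal S_v$ is a disjoint union of patterns. Each of their supports contains $v$, lies in $B_R(v)$, and has at most $M$ vertices.*

*(iii) If a pattern $\mathcal P$ has positive probability and its support $X$ is disjoint from $B_s(v)$, then*
$$\mathbb P(\mathcal S_v\mid\mathcal P)\le\alpha+\sum_{z\in X}w(v,z).$$

*(iv) $M|B_s|\,(\alpha+|B_{4R}|^2\gamma)\le\delta$, and $M\sum_vw(v,z)\le\delta$ for every $z$.*

*Proof.* Fix $\varepsilon\in(0,\lambda/8)$ with $\varepsilon\le c_*/10$. Then fix an integer $\kappa$ with
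$$\kappa c_*\ge c_*+5\Delta C_\varepsilon\log d.$$
For a large integer $\rho$, put
$$t=\rho^2,\quad n=\rho^4,\quad R=n^3,\quad s=5\Delta C_\varepsilon t,\quad J=\lfloor e^{4\varepsilon t}\rfloor .$$
We use two instances of the event from Section 4:
$$\mathcal G^0_v=\mathcal G_v(\varepsilon,t,\rho),\qquad \mathcal G^1_v=\mathcal G_v(\varepsilon/\kappa,\kappa t,\rho).$$
Both supply paths of length at most $J$. The first depends only on $B_s(v)$, while the second has a much smaller error bound.

Their cores are taken at the levels $\ell_0=C_\varepsilon t$ and $\ell_1=C_{\varepsilon/\kappa}\kappa t$. Put $\ell=\max(\ell_0,\ell_1)$. For large $\rho$ we have $5\Delta\ell\le n$ and $C_1\ell^2\le R^2$.

**Case A: $|B_\rho|\le\rho^{60}$ for all large $\rho$.** If $\mathcal G_v^0$ occurs and $B_\rho(v)$ meets the infinite $p$-cluster, then $v$ is good. By Proposition 4.2, Corollary 3.3 and Lemma 2.1(c), $v$ is bad with probability at most $\gamma=Ce^{-c\rho}$.

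Take $\mathcal R_v=\{v\text{ is bad}\}$, $\mathcal S_v=\varnothing$, $M=1$, $\alpha=0$ and $w=0$. All the volumes in (iv) are polynomial in $\rho$, so (iv) holds for large $\rho$.

**Case B: $|B_\rho|>\rho^{60}$ for infinitely many $\rho$.** Let $\rho\to\infty$ along these values. Then $\Phi(B_\rho)\ge c\rho^{30}$, so $\mathbb P_p(B_\rho\not\leftrightarrow\infty)\le e^{-R^2}$. Consequently
$$\mathbb P\big((\mathcal G_v^0)^c\big)\le2e^{-c_*t},\qquad \mathbb P\big((\mathcal G_v^1)^c\big)\le\alpha:=2e^{-\kappa c_*t}.$$

*The test.* We use the classical argument that bounds decision-tree depth by a product of certificate sizes (see [BW]).

First query the states of all edges with an endpoint in one of the $\omega_q$-cores $Q_u(\ell)$, $u\in B_{\rho+1}(v)$. Then treat each pair $u,u'$ of $\ell$-large vertices of $B_{\rho+1}(v)$ as follows. A *cut* is a set of at most $R^6$ edges of $B_n(v)$ that meets every path in $B_n(v)$ between their cores. A cut is *alive* if none of its edges has been found $p$-open. Repeat $J$ times: if some cut is alive, query all edges of the first such cut, in a fixed order.

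Let $\mathcal S_v$ be the event that, for some pair, a cut is still alive at the end. The outcomes of the test are disjoint patterns, so (ii) holds with $M=Je^{C\rho}$ for a large enough constant $C$.

We claim that
$$\mathcal S_v\cap(\mathcal G_v^0\cup\mathcal G_v^1)=\varnothing. \tag{6.1}$$
Indeed, cores increase with the level. So on either event, the cores of each pair are joined by a $p$-open path in $B_n(v)$ of length at most $J$. Every cut meets this path. Each round in which a cut is alive therefore reveals a new edge of the path, and after $J$ rounds no cut is alive.

*Proof of (i).* Put $\mathcal R_v=\{v\text{ is bad}\}\setminus\mathcal S_v$. If condition 1 fails, then $B_\rho(v)$ does not meet the infinite $p$-cluster.

If condition 2 fails for $u,u'$, then the $q$-cluster of $u$ in $B_R(v)$ contains $Q_u(\ell)$ and avoids $Q_{u'}(\ell)$. On the event of Proposition 5.1 there is then a $p$-closed cut. This cut stays alive, so $\mathcal S_v$ occurs. Thus (i) holds with $\gamma=e^{-R^2}+e^{-cR^2}$.

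*Proof of (iii).* On $\mathcal G_v^1$, choose for each relevant pair a path as in the definition of that event, uniformly at random. Let $X_v$ consist of the vertices of these paths, together with all vertices within distance $1$ of the cores $Q_u(\ell_1)$, $u\in B_{\rho+1}(v)$. Then $|X_v|\le M$, and the states of the edges inside $X_v$ force $\mathcal G_v^1$. Define
$$w(v,z)=\mathbb P\big(\mathcal G_v^1\setminus\mathcal G_v^0,\ z\in X_v\big).$$

To sample the law conditioned on $\mathcal P$, sample all states and then overwrite those prescribed by $\mathcal P$. Overwriting preserves $\mathcal G_v^0$, because $X$ avoids $B_s(v)$. It preserves $\mathcal G_v^1$ unless $X_v$ meets $X$. Now (6.1) gives (iii).

*Proof of (iv).* The function $w$ is invariant under automorphisms. By the mass-transport principle,
$$M\sum_vw(v,z)=M\sum_vw(z,v)\le2M^2e^{-c_*t}\le2e^{2C\rho-c_*t/5}\longrightarrow0 .$$
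Since $|B_s|\le d^{s+1}$, the choice of $\kappa$ gives $M|B_s|\alpha\le2d\,e^{C\rho+4\varepsilon t-c_*t}\to0$. Finally, $M|B_s||B_{4R}|^2=e^{O(R)}$, while $\gamma\le 2e^{-cR^2}$. ∎

## 7. Bad vertices form small clusters

Fix the parameters of Proposition 6.1 with $\delta=1/(12|B_\Delta|)$. For a finite nonempty set $A$, let $F(A)$ consist of $A$ and all vertices reachable from $A$ by jumps of length at most $\Delta$, each landing on a bad vertex.

**Theorem 7.1.** *There are $c,C>0$ such that $\mathbb E\,e^{c|F(A)|}\le e^{C|A|}$ for all finite nonempty $A$ and all $q\in[q_0,1]$.*

*Proof.* Put $D=|B_{4R}|$ and fix an enumeration of $V$.

*Step 1: histories.* A *history* is a run of the following procedure. The procedure keeps a list of *blocks* $Z_1,Z_2,\ldots\subset V$, initially the singletons of $A$.

At each step, consider the pairs $(i,v)$ such that $v\in Z_i^\Delta$, $v$ lies in no block, and $v$ has not been examined. If there are none, the history is *complete*. Otherwise take the lexicographically first pair, examine $v$, and call $Z_i$ the *parent* of the step. Then make one of the following moves.

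- *Skip.* Do nothing.
- *Ordinary selection.* Choose one of the patterns making up $\mathcal S_v$, with support $X$ say, and append the block $X^s$. The selection has centre $v$, and its event is the pattern.
- *Rare selection.* Choose $v'\in B_{2R}(v)$ at distance greater than $2R$ from all earlier centres, and append the block $B_{4R}(v')$. The selection has centre $v'$, and its event is $\mathcal R_{v'}$.

A new block always contains $v$ and has at most $D$ vertices. An ordinary block has at most $M|B_s|$ vertices.

Histories are deterministic objects. For a finite history $h$, let $m(h)$ be its number of selections and $\mathcal H(h)$ the intersection of their events.

*Step 2: a weighted count.* At each step put $\pi=1/D$ if the parent is a rare block, and $\pi=1$ otherwise. Give an ordinary selection the weight $6\pi$, and a rare selection the weight $6\pi D$. Let $y(h)$ be the product of the weights in $h$.

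Consider a step examining $v$ after a history $h$ with $\mathbb P(\mathcal H(h))>0$. The ball of radius $R$ about any rare centre is disjoint from $B_R(v)$ and from the balls of radius $R$ about all other centres. The ordinary events together form one pattern, whose support $X$ avoids $B_s(v)$. So (i) and (iii) give
$$\mathbb P(\mathcal S_v\mid\mathcal H(h))\le\alpha+\sum_{z\in X}w(v,z),\qquad\mathbb P(\mathcal R_{v'}\mid\mathcal H(h))\le\gamma$$
for each permitted $v'$. Summed over all selections available at this step, weight times conditional probability is therefore at most
$$b:=6\pi(\alpha+D^2\gamma)+6\sum_{z\in X}w(v,z).$$

Define $\mu(h)=y(h)\,\mathbb P(\mathcal H(h))\exp(-\sum b)$, where the sum is over the steps of $h$. The one-step extensions of $h$, including the skip, have total $\mu$-mass at most $(1+b)e^{-b}\mu(h)\le\mu(h)$. Hence the complete histories have total $\mu$-mass at most $1$.

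A block $Z_i$ is the parent of at most $|B_\Delta||Z_i|$ steps, and for these steps $\pi|Z_i|\le M|B_s|$. Each vertex is examined at most once, and always $|X|\le Mm(h)$. So (iv) gives
$$\sum b\le6|B_\Delta|\delta\,(|A|+m(h))+6\delta\, m(h)\le|A|+m(h).$$
We conclude that
$$\sum_{h\text{ complete}}y(h)\,e^{-m(h)}\,\mathbb P(\mathcal H(h))\le e^{|A|}. \tag{7.1}$$

The selections of $h$ form a forest under the parent relation. If this forest has at most $k$ leaves, then the number of selections with a rare parent is at most $k$ plus the number of rare selections. In that case $y(h)\ge6^{m(h)}D^{-k}$. Since $6>2e$, (7.1) gives
$$\sum_{\substack{h\text{ complete}\\ \text{at most $k$ leaves}}}2^{m(h)}\,\mathbb P(\mathcal H(h))\le D^ke^{|A|}. \tag{7.2}$$

*Step 3: the history of a configuration.* Given the configuration, run the procedure as follows.

- If the examined vertex $v$ is good, skip.
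- If $v$ is bad and $\mathcal R_{v'}$ occurs for some $v'\in B_{2R}(v)$, make a rare selection at the first such $v'$.
- Otherwise $\mathcal S_v$ occurs. Select the pattern that occurs.

The rare selection is permitted. Indeed, $v$ is at distance greater than $4R$ from earlier rare centres. Also, no earlier ordinary centre lies within $2R$ of $v'$, since that step would then have made a rare selection.

Let $N\le\infty$ be the number of selections. Mark $k$ of them, and retain only the marked selections and their ancestors. We claim that making just the retained selections, and skipping otherwise, is a complete history with the same parents.

To see this, note that in any history the pairs $(i,v)$ increase lexicographically, and the parent of $v$ is the first block within distance $\Delta$ of $v$. Deleting other blocks preserves this parent and the relative order of the retained pairs. It cannot cover an uncovered vertex or violate the distance condition for a rare selection. The claim follows by induction over the retained selections.

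The resulting history $h$ has at most $k$ leaves, and $\mathcal H(h)$ occurs. It arises from at most $2^{m(h)}$ marked sets. By (7.2),
$$\mathbb E\binom Nk\le D^ke^{|A|}\quad\text{for all }k,\qquad\text{so}\qquad \mathbb E\Big(1+\frac1{2D}\Big)^N\le2e^{|A|}.$$

In particular the procedure terminates almost surely. Let $Z$ be the union of its blocks. Every vertex of $Z^\Delta\setminus Z$ was examined and skipped, and so is good. Hence $F(A)\subset Z$ and $|F(A)|\le|A|+DN$. ∎

## 8. Proofs of Theorems 1 and 2

Let $E(A)$ be the set of edges lying in $B_R(v)$ for some $v\in F(A)^\Delta$. This is a function of the configuration $\omega=\omega_q$, and the function does not depend on $q\in[q_0,1]$. By Theorem 7.1,
$$\mathbb E_q\,e^{c|E(A)|}\le e^{C|A|}. \tag{8.1}$$

The set $E(A)$ increases with $A$. It also has a *stopping property*: if $\omega'$ agrees with $\omega$ on $E(A)$, then $\omega'$ has the same set $E(A)$. This holds because every vertex of $F(A)^\Delta$ keeps its status as good or bad.

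The next lemma is the geometric argument of [GP].

**Lemma 8.1.** *Let $A$ be finite and connected. In any configuration, if $x,y\in A$ are connected, then they are connected by an open path in $E(A)$.*

*Proof.* If $x$ is not $\ell$-large, its cluster lies in $B_R(x)$ and we are done. Otherwise every vertex of an open path from $x$ to $y$ is large.

Put $F=F(A)$. Edges with an endpoint in $F$ belong to $E(A)$. So it suffices to replace each maximal subpath lying in $V\setminus F$. Let $u,u'$ be the ends of such a subpath. They lie in the connected set $F^\Delta$.

Lemma 2.1(b) gives a path $u=v_0,\ldots,v_k=u'$ in $F^\Delta\setminus F$. All its vertices are good. Choose large vertices $z_i\in B_\rho(v_i)$ with $z_0=u$ and $z_k=u'$. Both $z_i$ and $z_{i+1}$ lie in $B_{\rho+1}(v_i)$, so they are connected in $B_R(v_i)$. ∎

**Proof of Theorem 1.** Assume $x\ne y$, and let $A$ be a geodesic from $x$ to $y$, so that $|A|\le2t$. If $x\leftrightarrow y$, then $d_\omega(x,y)\le|E(A)|$. By (8.1), $\mathbb P_q(|E(A)|>Kt)\le e^{2Ct-cKt}$. Take $K=(2C+1)/c$. ∎

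**Proof of Theorem 2(b).** Fix a geodesic ray $o=v_0,v_1,\ldots$ and put $A_k=\{v_0,\ldots,v_k\}$. Let $\sigma$ be the least $k$ such that $E(A_k)$ is finite and its closed edges separate $o$ from infinity. If $\sigma<\infty$, then $\mathcal K_o$ is finite.

Conversely, suppose that $\mathcal K_o$ and $E(A_k)$ are finite, and that some $v_j\in A_k$ lies in an infinite cluster. Open all edges outside $E(A_k)$. By the stopping property and Lemma 8.1, $o$ is still not connected to $v_j$. Only finitely many edges are now closed and $G$ has one end, so the cluster of $v_j$ is the only infinite cluster. Thus $\sigma\le k$.

By Corollary 3.3 and Lemma 2.1(c),
$$\mathbb P_q(|\mathcal K_o|<\infty,\ \sigma>k)\le\mathbb P_q(A_k\not\leftrightarrow\infty)\le Ce^{-ck}.$$
In particular $\{\sigma<\infty\}=\{|\mathcal K_o|<\infty\}$ almost surely. Taking $k=\lfloor c'm\rfloor$ with $c'$ small, and applying (8.1) to $A_k$, gives
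$$\mathbb P_q\big(\sigma<\infty,\ |E(A_\sigma)|>m\big)\le Ce^{-cm}. \tag{8.2}$$
This proves (b). ∎

**Proof of Theorem 2(c).** We use Kesten's argument [Ke]. By the stopping property, $\{\sigma<\infty\}$ is a disjoint union of cylinder events, each prescribing the configuration on $E(A_\sigma)$. Say the $i$-th has $a_i$ open and $b_i$ closed edges. Then
$$1-\theta(q)=\sum_iq^{a_i}(1-q)^{b_i}\qquad(q_0\le q\le1).$$
Fix $q\in(q_0,1)$. By (8.2), $\sum_iq^{a_i}(1-q)^{b_i}e^{c(a_i+b_i)}<\infty$ for some $c>0$. So $\sum_i z^{a_i}(1-z)^{b_i}$ converges uniformly on
$$\{z\in\mathbb C:|z|\le e^cq,\ |1-z|\le e^c(1-q)\},$$
which is a neighbourhood of $q$. Since $q_0>p_u$ was arbitrary, $\theta$ is analytic on $(p_u,1)$.

For $\mathbb P_q(x\leftrightarrow y)$, let $A$ be a geodesic from $x$ to $y$. By Lemma 8.1, the event $\{x\leftrightarrow y\}$ is, up to a null set, a disjoint union of cylinders on $E(A)$. The same argument applies, using (8.1). ∎

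**Proof of Theorem 2(a).** If $m$ closed edges separate $x$ from infinity, then $\operatorname{diam}\mathcal K_x\le2\Delta m$ by Lemma 2.1(c). Choose $\delta<1/4$ small. Each of the following then fails with probability at most $Ce^{-cr}$.

- The ball $B_{\delta r}(o)$ meets the infinite cluster, by Corollary 3.3.
- Every finite cluster meeting $B_{\delta r}(o)$ has diameter less than $r/2$, by (b).
- Any two connected vertices of $B_{\delta r}(o)$ are at chemical distance at most $r/2$, by Theorem 1.

The last two use union bounds over at most $d^{2\delta r+2}$ choices. Together with uniqueness of the infinite cluster, the three events imply (a). ∎

## 9. Proof of Theorem 4

We construct an amenable limit of virtually free groups, in the spirit of the amenable lacunary hyperbolic groups of [OOS].

**The groups.** At stage $n$ we have a finite group $A_n$ generated by involutions $a_0,\ldots,a_n$, with two properties:

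- $a_n\notin\langle a_0,\ldots,a_{n-1}\rangle$;
- the map $a_i\mapsto a_{i+1}$ extends to an isomorphism $\langle a_0,\ldots,a_{n-1}\rangle\to\langle a_1,\ldots,a_n\rangle$.

Start with $A_0=\mathbb Z/2\mathbb Z$. Form the HNN extension
$$\Gamma_n=\langle A_n,b\mid ba_ib^{-1}=a_{i+1},\ 0\le i<n\rangle .$$
It is generated by $a_0$ and $b$. It is virtually free, and hence residually finite. By Britton's lemma, $a_{n+1}:=ba_nb^{-1}\notin A_n$.

Choose $r_n$ larger than all earlier choices, so that the $r_n$-ball of $\Gamma_n$ contains $A_n\cup\{a_{n+1}\}$ and
$$f(r_n)\le\exp(-|A_n|^3).$$
Take a homomorphism $\varphi$ from $\Gamma_n$ to a finite group that is injective on this ball. Let $A_{n+1}$ be generated by $\varphi(a_0),\ldots,\varphi(a_{n+1})$, and rename these generators $a_0,\ldots,a_{n+1}$.

The first property for $A_{n+1}$ follows from injectivity. The second follows by conjugating with $\varphi(b)$. Also, $\varphi$ factors through the natural surjection $\Gamma_n\to\Gamma_{n+1}$, which is therefore injective on the $r_n$-ball.

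Let $\Gamma$ be the direct limit and $G$ its Cayley graph for $a_0,b^{\pm1}$. The map $\Gamma_n\to\Gamma$ is injective on the $r_n$-ball.

The height map $\Gamma\to\mathbb Z$, given by $a_0\mapsto0$ and $b\mapsto1$, has kernel generated by the elements $b^ia_0b^{-i}$. Any finitely many of these lie in a conjugate of some $A_n$. So the kernel is locally finite and $\Gamma$ is amenable.

The $2^{n+1}$ elements $a_0^{e_0}\cdots a_n^{e_n}$, with $e_i\in\{0,1\}$, are distinct and have length at most $3n+1$. So $G$ has exponential growth. Hence $p_c<1$, and by amenability the infinite cluster is unique for every $q>p_c$ (see [LP]).

**A bottleneck.** Let $\Pi_n=\{\{g,gb\}:g\in A_n\}$. In the Cayley graph of $\Gamma_n$, every path from $1$ to $b$ uses $\Pi_n$. Indeed, its projection $g\mapsto gA_n$ to the Bass–Serre tree must cross the edge between $A_n$ and $bA_n$.

A path in $G$ from $1$ to $b$ of length at most $r_n$ lifts to a path from $1$ to $b$ in $\Gamma_n$. So if $\Pi_n$ is closed in $G$, then $d_\omega(1,b)>r_n$.

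**The lower bound.** Fix $q\in(p_c,1)$. We use the following consequence of [DERST, Theorem 2]: on any infinite transitive graph and for any $q>p_c$, there is $c>0$ such that $\mathbb P_q(S\not\leftrightarrow\infty)\le e^{-c\Phi(S)}$ for all finite $S$.

Let $I^-=\{1,b^{-1},\ldots,b^{-k}\}$ and $I^+=\{b,\ldots,b^{k+1}\}$. By (2.1), $\Phi(I^\pm)\ge c\sqrt k$. Hence
$$\mathbb P_q\big(I^\pm\not\leftrightarrow\infty\text{ without using }\Pi_n\big)\le(1-q)^{-|A_n|}e^{-c\sqrt k}\le\tfrac12$$
for $k=\lceil C|A_n|^2\rceil$, where $C$ does not depend on $n$.

Require that $I^-$ and $I^+$ both connect to infinity without using $\Pi_n$, that the $2k$ edges along them be open, and that $\Pi_n$ be closed. Those $2k$ edges are not in $\Pi_n$, because edges of $\Pi_n$ join heights $0$ and $1$. On this event, $1$ and $b$ both lie in the unique infinite cluster. By Harris' inequality and independence,
$$\mathbb P_q\big(r_n<d_\omega(1,b)<\infty\big)\ge\tfrac14q^{2k}(1-q)^{|A_n|}\ge\exp(-|A_n|^3)\ge f(r_n)$$
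for all large $n$. ∎
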